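\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\I}{\mathbf I}
\newcommand{\const}{\mathcal O(1)}
\newcommand{\mcD}{\mathcal D}
\newcommand{\mcE}{\mathcal E}
\newcommand{\mcC}{\mathcal C}
\newcommand{\mfm}{\mathfrak m}
\newcommand{\mfa}{\mathfrak a}
\newcommand{\mfc}{\mathfrak c}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}
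\newcommand{\Lloc}{L^1_{\mathrm{loc}}}
\newcommand{\cont}{\mathrm{cont}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Fine structure without genuine nonlinearity]{The fine structure of BV solutions\\ to general hyperbolic systems of conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the pointwise structure of small BV solutions to an arbitrary strictly hyperbolic system of conservation laws. Outside a countable set, a solution is either continuous or has a single admissible jump with uniform non-tangential limits. The jumps lie on countably many curves whose speeds have bounded variation, and the blow-up of the solution converges at every point. For systems, structure theorems of this kind were known when each field is piecewise genuinely nonlinear or linearly degenerate. The proof rests on a kinetic equation for the waves of the exact solution, which we derive from the local-in-time cost functional of Baitenov and Modena.
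\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a smooth map from a neighborhood of $0\in\R^n$ into $\R^n$. This paper describes the pointwise behavior of solutions to
\begin{equation}\label{eq:cl}
u_t+f(u)_x=0,\qquad u(0,\cdot)=\bar u .
\end{equation}
The only hypothesis on the flux is \emph{strict hyperbolicity}: the eigenvalues $\lambda_1<\dots<\lambda_n$ of $Df$ are real and distinct. The characteristic fields need not be genuinely nonlinear (GNL) or linearly degenerate (LD), not even piecewise.

By a \emph{solution} we mean a trajectory $u(t)=S_t\bar u$ of the vanishing viscosity semigroup of Bianchini and Bressan \cite{BB}, with $|\bar u(-\infty)|+\TV(\bar u)$ small. Each $u(t,\cdot)$ is taken right continuous, so $u$ has a value at every point of $\Pi:=(0,\infty)\times\R$. For $P=(t_0,x_0)\in\Pi$ we write $u^\pm:=u(t_0,x_0\pm)$, and we set
\[
J:=\{P\in\Pi:\ u^-\ne u^+\}.
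\]
Our results are summarized in two theorems. The first is the structure theorem. The second contains the equation behind it and three further consequences of that equation.

\begin{thmA}
For every solution $u$ there is a countable set $\Theta\subset\Pi$ with the following properties.
\begin{enumerate}[(i)]
\item \underline{Continuity}: $u$ is continuous in $(t,x)$ at every point of $\Pi\setminus(J\cup\Theta)$.
\item \underline{One-sided limits}: at every $P\in J\setminus\Theta$ the states $u^\pm$ form a single Liu admissible discontinuity, with some speed $\sigma_0$. For every $\eta>0$, $u(t,x)\to u^\pm$ as $(t,x)\to P$ in the sector
\[
\pm\big(x-x_0-\sigma_0(t-t_0)\big)>\eta|t-t_0|.
\]
\item \underline{Shock curves}: $J$ is covered by countably many Lipschitz graphs $x=\gamma_j(t)$ with $\dot\gamma_j\in\BV(\R)$. If $\gamma_j$ passes through $P\in J\setminus\Theta$, then $\dot\gamma_j(t_0)=\sigma_0$.
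\item \underline{Intermediate states}: every limit value $w$ of $u$ at $P\in J\setminus\Theta$ lies between $u^-$ and $u^+$ and satisfies $f(w)-f(u^-)=\sigma_0(w-u^-)$. If there are finitely many limit values, they are attained in regions separated by Lipschitz curves through $P$. If the jump is simple (that is, strictly Liu admissible) or belongs to an LD field, one curve suffices.
\end{enumerate}
\end{thmA}

\begin{thmB}
Every solution $u$ has the following properties.
\begin{enumerate}[(i)]
\item \underline{Kinetic equation}: the distribution $\chi(t)$ of the waves of $u(t)$ by position $x$, sign and speed $\sigma$ satisfies
\[
\partial_t\chi+\sigma\,\partial_x\chi=\mfc+\partial_\sigma\mfa,
\]
where $\mfc$ and $\mfa$ are measures of total mass $\const\TV(\bar u)$ and $\const\TV(\bar u)^2$.
\item \underline{Radial estimate}: for every $P\in\Pi$,
\[
\int_{\Pi\setminus\{P\}}\frac{|(t-t_0)u_t+(x-x_0)u_x|}{(t-t_0)^2+(x-x_0)^2}\le\const\TV(\bar u).
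\]
\item \underline{Tangents}: at every $P\in\Pi$, without exception, the maps $u(t_0+\rho t,x_0+\rho x)$ converge to a self-similar solution as $\rho\downarrow0$.
\item \underline{Stability}: if $\bar u_m\to\bar u$ in $\Lloc$, then, along a subsequence and outside a countable set, every simple jump of $u$ is a limit of jumps of $S_t\bar u_m$ whose strength stays bounded below.
\end{enumerate}
\end{thmB}

The terms left informal here are made precise in Sections~\ref{s:chi}--\ref{s:further}.

\subsection{On the structure problem}
Outside an $\mathcal H^1$-negligible set, any BV function of two variables is approximately continuous or has an approximate jump. The structure problem asks whether, for solutions of \eqref{eq:cl}, the exceptional set is countable and the approximate limits are true limits.

The first results are due to DiPerna \cite{DP}, for GNL systems of two equations, and to Liu \cite{Liu81}, for piecewise GNL systems. Bressan and LeFloch \cite{BL} obtained uniform one-sided limits, self-similar tangents and stability of shocks for GNL systems. LD fields are included in \cite[Theorem~10.4]{Br}. Bianchini and Yu \cite{BY1} proved the structure theorem with uniform limits for piecewise GNL systems. Ancona, Caravenna and Marson \cite{ACM} allowed each field to be piecewise GNL or LD, and added source terms, which we do not consider. Arbitrary fluxes have been treated for $n=1$ in \cite{BY2,BMa}, by methods specific to scalar equations.

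The proofs in \cite{BL,Br,BY1,ACM} select the large fronts of a front tracking approximation and follow them to the limit. For a general flux, an arbitrarily weak interaction can dissolve a large jump into a continuous wave, so there may be no front to follow. In fact \cite{BY1} contains a $2\times2$ system for which the theorem of that paper fails as stated. To our knowledge, the problem for general systems has remained open. Theorem~A solves it, and item (iv) returns the known local pictures under the old hypotheses (Remark~\ref{rmk:classical}).

\subsection{On the role of the cost functional}
Bianchini and Modena \cite{BMo} proved that the total change of speed of the waves in a Glimm approximation is $\const\TV(\bar u)^2$. This suggests a kinetic equation for a weak limit of the approximate wave distributions. Such a limit, however, could contain waves that the exact solution does not have.

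Baitenov and Modena \cite{BaMo1,BaMo2} recently obtained the same bound from a functional $\Upsilon$ that depends only on the present profile and is defined on all small BV maps. This is the idea on which we build. We show that the change of the wave distribution is paid for by a drop of $\Upsilon$ and of the total strength in two situations: along the Glimm scheme, and in passing to an $L^1$ limit. When the two estimates are added, all approximate quantities cancel. What remains is an estimate for the exact solution alone, and it gives the kinetic equation.

The possibility of using $\Upsilon$ to study fine properties is raised in \cite[Section~1.4]{BaMo1}, together with the project of completing the Lagrangian representation begun in \cite{Mo}. We use no Lagrangian representation and trace no waves.

\subsection{On the other ingredients}
Several further ideas have known ancestors. Semicontinuity of interaction functionals goes back to \cite{BaBr}. Our sampling argument follows \cite[Sections~8 and~10]{BaMo2}, and Theorem~\ref{thm:defect} is in the spirit of Reshetnyak's continuity theorem \cite{Re}. Freezing the speeds in order to exploit an equidistributed sequence is Liu's idea \cite{Liu77}. Balance laws for wave measures, without the speed variable, appear in \cite{BC}. The blow-up of a kinetic equation was used for scalar laws in \cite{DOW}. The radial estimate is modeled on Radon's bound \cite{Ra} for the angle that a curve of finite total curvature sweeps around a point.

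\subsection{Structure of the paper}
Section~\ref{s:recall} states the results that we quote. Section~\ref{s:chi} defines the wave distribution and studies it under $L^1$ limits. Theorem~B(i) is proved in Section~\ref{s:kinetic}, and Theorem~B(ii)--(iii) in Section~\ref{s:tangent}. Section~\ref{s:structure} proves Theorem~A(i), (ii) and (iv), apart from the assertion on LD fields. Section~\ref{s:curves} proves Theorem~A(iii). LD fields and Theorem~B(iv) are treated in Section~\ref{s:further}. The set $\Theta$ is the union of the countable sets in Theorems~\ref{thm:structure}, \ref{thm:curves} and~\ref{thm:LD}.

\subsection{Notation}
\begin{itemize}
\item $\const$ is a quantity bounded by a constant depending only on $f$.
\item $r_k,\ell_k$ are right and left eigenvectors of $Df$, with $|r_k|=1$ and $\ell_j\cdot r_k=\delta_{jk}$.
\item $\Lambda_1,\dots,\Lambda_n$ are disjoint compact intervals with $\lambda_k(0)$ interior to $\Lambda_k$. We assume $\Lambda_k\subset(0,1)$. This is achieved by a change of variables $(t,x)\mapsto(\alpha t,x+\beta t)$, which affects only the constants.
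\item $\I(s)$ is the closed interval with endpoints $0$ and $s$.
\item $\|u\|_{\BV}:=|u(-\infty)|+\TV(u)$ and $\mcD:=\{u:\|u\|_{\BV}<\delta_1\}$. The subset $\mcD_c$ consists of the maps for which $u_x$ has compact support.
\item Initial data satisfy $\|\bar u\|_{\BV}<\delta_0$. The constants $\delta_0\ll\delta_1\ll1$ depend only on $f$, and are such that all exact and approximate solutions below stay in $\mcD$.
\item $\Xi:=\{-1,1\}\times[0,1]$, with points $\xi=(e,\sigma)$, is the space of signs and speeds. We write $\pair{\mu}{g}$ for $\int g\,d\mu$.
\end{itemize}

\section{Riemann problems, the functional $\Upsilon$ and the Glimm scheme}\label{s:recall}

This section collects the results that we use without proof.

\subsection{The semigroup and the Riemann problem}
By \cite{BB}, the trajectories of $S$ are Liu admissible weak solutions, and $S$ commutes with translations and with the rescaling of $(t,x)$. Moreover $\TV(S_tu)\le\const\TV(u)$, the map $t\mapsto S_tu$ is uniformly Lipschitz in $L^1$, and for some $L=\const$
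\begin{equation}\label{eq:local}
\int_a^b|S_tu-S_tv|\,dx\le L\int_{a-Lt}^{b+Lt}|u-v|\,dx .
\end{equation}

We take the solution of the Riemann problem from \cite{BB}, in the form given in \cite[Section~3.1 and Lemma~3.6]{BaMo2}. To small states $a,b$ it associates \emph{strengths} $s_k=s_k(a,b)$, Lipschitz in $(a,b)$. For each $\tau\in\I(s_k)$ it provides a \emph{speed} $\sigma_k(\tau)\in\Lambda_k$, nondecreasing in $|\tau|$, and a unit vector $\tilde r_k(\tau)$. They satisfy
\begin{equation}\label{eq:R1}
\begin{gathered}
s_k=\ell_k(a)\cdot(b-a)+\const|b-a|^2,\\
|\sigma_k(\tau)-\lambda_k(a)|+|\tilde r_k(\tau)-r_k(a)|\le\const|b-a|.
\end{gathered}
\end{equation}
The solution is $R_{a,b}(x/t)$, where
\begin{equation}\label{eq:R2}
R_{a,b}(y)=a+\sum_{k=1}^n\sgn s_k\int_{\{\tau\in\I(s_k):\,\sigma_k(\tau)\le y\}}\tilde r_k(\tau)\,d\tau .
\end{equation}
We call $\tau\in\I(s_k)$ a \emph{$k$-wave} of $(a,b)$, with sign $\sgn s_k$ and speed $\sigma_k(\tau)$.

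We also use the standard \emph{splitting property}. If $w=R_{a,b}(\theta)$, then the waves of $(a,w)$ are those of $(a,b)$ with speed $\le\theta$, and the waves of $(w,b)$ are those with speed $>\theta$. Signs and speeds are unchanged. Indeed, $\sigma_k$ is the derivative of the convex or concave envelope of the reduced flux. The point where $\sigma_k$ passes $\theta$ is a contact point of this envelope, so both parts of the wave curve solve the fixed point problem that defines wave curves.

\subsection{The functional $\Upsilon$}
For $u\in\mcD$, the $k$-th \emph{wave measure} $\mu_k$ has continuous part $\mu_k^\cont=\ell_k(u)\cdot u_x^\cont$ and atoms $\mu_k(\{x\})=s_k(u(x-),u(x))$. The total strength $V(u):=\sum_k|\mu_k|(\R)$ is comparable to $\TV(u)$. The functional of \cite{BaMo2} is
\[
\Upsilon=C_1V^2+C_2\mathcal Q^{\mathrm{GBB}}-\mathcal Q^{\mathrm{cost}} .
\]
Here $\mathcal Q^{\mathrm{GBB}}$ is the interaction potential of \cite{Gl,Bi}. The last term assigns to each jump a \emph{cost}, which measures the largest change of speed that can be spent in assembling the jump by successive mergers. We need only the properties listed in Theorem~\ref{thm:BaMo}.

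A \emph{step function} is a piecewise constant map with finitely many jumps. We describe it by its list of successive values, with repetitions allowed. A \emph{grid} for $u\in\mcD_c$ is a set $X=\{x_0<\dots<x_p\}$ with $\operatorname{supp}u_x\subset(x_0,x_p)$. Its \emph{cells} are the intervals $(x_{i-1},x_i]$, and $|X|$ is their maximal length. The \emph{sampling} $u^X\in\mcD_c$ is the step function with values $u(x_0),\dots,u(x_p)$ and jumps at $x_1,\dots,x_p$.

An \emph{interaction} is the passage from a step function $v$ with three consecutive values $a,b,c$ to the step function $\hat v$ obtained by deleting $b$. Let $s_k',s_k'',s_k$ be the strengths of $(a,b)$, $(b,c)$, $(a,c)$. Label their $k$-waves by $\I(s_k')$, $s_k'+\I(s_k'')$, $\I(s_k)$ respectively. Almost every $\tau\in\I(s_k'+s_k'')$ belongs to exactly one of the first two intervals. We denote the speed of that incoming wave by $\sigma_k^\inn(\tau)$, and the speeds in $(a,c)$ by $\sigma_k^\out$.

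\begin{theorem}[Baitenov--Modena \cite{BaMo2}]\label{thm:BaMo}
There is a constant $\kappa$, depending only on $f$, such that $W:=\kappa\Upsilon$ has the following properties on $\mcD$.
\begin{enumerate}[(a)]
\item $0\le W(u)\le\const\TV(u)^2$.
\item In every interaction,
\[
\sum_k\|\sigma_k^\inn-\sigma_k^\out\|_{L^1(\I(s_k'+s_k'')\cap\I(s_k))}+2\sum_k|s_k-s_k'-s_k''|\le W(v)-W(\hat v).
\]
\item If $v$ is a step function with jumps in $\e\Z$ and $S_\e v\in\mcD$, then $W(S_\e v)=W(v)$.
\item $W(u^X)\le W(u)$.
\item On step functions, $W$ depends only on the list of values. It is continuous on lists of a given length.
\item $W$ is lower semicontinuous in $\Lloc$.
\end{enumerate}
\end{theorem}

In \cite{BaMo2}, item (a) is Theorem~4.1, and (b) is Theorem~5.3 together with Propositions~5.5--5.6. Items (c)--(f) are Theorem~6.1, Corollary~8.3, Proposition~9.3 and Theorem~10.1. From now on we put
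\[
G:=V+W .
\]

\subsection{The Glimm scheme}\label{ss:glimm}
Let $v\in\mcD_c$, $h>0$, $\e=h/N$, and let $(\theta_j)_{j\ge1}\subset[0,1]$. Define step functions $v_0,\dots,v_N$ by
\[
v_0(x)=v(i\e),\qquad v_{j+1}(x)=(S_\e v_j)\big((i+\theta_{j+1})\e\big),\qquad x\in[i\e,(i+1)\e).
\]

\begin{theorem}[\cite{Bi,MB}]\label{thm:glimm}
There is an equidistributed sequence $(\theta_j)$ with the following property. If $\|v\|_{\BV}$ is small, then $v_j$ and $S_\e v_j$ have norm $\const\|v\|_{\BV}$, and $\|v_N-S_hv\|_{L^1}\to0$ as $N\to\infty$.
\end{theorem}

\section{The wave distribution}\label{s:chi}

\begin{definition}
The \emph{wave distribution of a jump} $(a,b)$ is the measure $\omega(a,b)$ on $\Xi$ given by
\[
\pair{\omega(a,b)}{g}=\sum_k\int_{\I(s_k)}g\big(\sgn s_k,\sigma_k(\tau)\big)\,d\tau .
\]
The \emph{wave distribution of $u\in\mcD$} is the measure $\chi[u]$ on $\R\times\Xi$ given by
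\begin{align*}
\pair{\chi[u]}{\psi}={}&\sum_x\pair{\omega(u(x-),u(x))}{\psi(x,\cdot)}\\
&+\sum_k\int\psi\big(x,\sgn\mu_k^\cont(x),\lambda_k(u(x))\big)\,|\mu_k^\cont|(dx).
\end{align*}
\end{definition}

Thus $\chi[u]$ is nonnegative, has mass $V(u)$, and depends locally on $u$. We say that a Lipschitz function $\psi$ is \emph{of type $(A,B)$} if $|\psi|\le A$ and its Lipschitz constant in $\sigma$ is at most $B$. When $A,B\ge0$ are given, we write
\[
\mcE:=AG+BW .
\]
The map $u\mapsto\chi[u]$ is not continuous in $L^1$. The main result of this section bounds the failure of continuity by the loss of $\mcE$.

\begin{theorem}[Defect estimate]\label{thm:defect}
Let $u_m,u\in\mcD_c$ have derivatives supported in a common compact set. Suppose that $\|u_m-u\|_{L^1}\to0$, $G(u_m)\to G_*$ and $W(u_m)\to W_*$. Then $G(u)\le G_*$, $W(u)\le W_*$, and for every $\psi$ of type $(A,B)$
\[
\limsup_m\big|\pair{\chi[u_m]-\chi[u]}{\psi}\big|\le AG_*+BW_*-\mcE(u).
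\]
\end{theorem}

We first record how $\chi[u]$ controls $u$. We then prove the theorem by treating a single interaction, a sampling, and a limit, in this order.

\subsection{Derivatives of $u$ in terms of $\chi[u]$}

\begin{lemma}\label{l:deriv}
Let $u\in\mcD$, let $F\subset\R$ be a bounded Borel set, let $c\in C(\R)$, and let $e=\pm1$. Then
\begin{align}
|u_x|(F)&\le\chi[u](F\times\Xi),\label{eq:d1}\\
|f(u)_x-c\,u_x|(F)&\le\int_{F\times\Xi}|\sigma-c(x)|\,d\chi[u],\label{eq:d2}\\
\big(e\,\ell_k(0)\cdot u_x\big)^-(F)&\le\const\,\chi[u]\big(F\times(\Xi\setminus(\{e\}\times\Lambda_k))\big).\label{eq:d3}
\end{align}
\end{lemma}

\begin{proof}
By the chain rule, the continuous parts of $u_x$ and $f(u)_x$ are $\sum_kr_k(u)\mu_k^\cont$ and $\sum_k\lambda_k(u)r_k(u)\mu_k^\cont$. For a jump $(a,b)$, the map $R_{a,b}(x/t)$ is a weak solution, so $f(R_{a,b})'=yR_{a,b}'$ as measures. Hence \eqref{eq:R2} gives
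\[
b-a=\sum_k\sgn s_k\int_{\I(s_k)}\tilde r_k\,d\tau,\qquad f(b)-f(a)=\sum_k\sgn s_k\int_{\I(s_k)}\sigma_k\tilde r_k\,d\tau .
\]
The three inequalities follow, because $r_k$ and $\tilde r_k$ are unit vectors whose product with $\ell_k(0)$ is positive.
\end{proof}

\subsection{Interactions}

\begin{lemma}\label{l:inter}
In an interaction, for every $g\colon\Xi\to\R$ of type $(A,B)$,
\[
\big|\pair{\omega(a,b)+\omega(b,c)-\omega(a,c)}{g}\big|\le\mcE(v)-\mcE(\hat v).
\]
Moreover, $\omega(a,b)$ is weakly continuous on $\{|a|+|b-a|<\delta_1\}$.
\end{lemma}

\begin{proof}
Match the incoming and the outgoing $k$-wave that carry the same label $\tau\in\I(s_k'+s_k'')\cap\I(s_k)$. Both have the sign of $\tau$. By Theorem~\ref{thm:BaMo}(b), the matched waves contribute at most $B(W(v)-W(\hat v))$. The unmatched waves have total mass
\begin{equation}\label{eq:unmatched}
\begin{aligned}
&\sum_k\Big(|s_k'|+|s_k''|-|s_k'+s_k''|+|s_k-s_k'-s_k''|\Big)\\
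&\qquad\le V(v)-V(\hat v)+2\sum_k|s_k-s_k'-s_k''|\le G(v)-G(\hat v).
\end{aligned}
\end{equation}
This proves the inequality.

For continuity, apply the inequality twice to the list $(a',a,b,b')$, deleting $a$ and $b$, and let $(a',b')\to(a,b)$. The drop of $\mcE$ tends to zero by Theorem~\ref{thm:BaMo}(e) and the continuity of $s_k$. The masses of $\omega(a',a)$ and $\omega(b,b')$ also tend to zero. Hence $\omega(a',b')\rightharpoonup\omega(a,b)$.
\end{proof}

\subsection{Samplings}

\begin{lemma}\label{l:sample}
Let $u\in\mcD_c$. As $|X|\to0$, we have $\pair{\chi[u^X]}{\psi}\to\pair{\chi[u]}{\psi}$ for every bounded Lipschitz $\psi$. Also $W(u^X)\to W(u)$ and $G(u^X)\to G(u)$.
\end{lemma}

\begin{proof}
Fix $\eta>0$ and let $Z$ be the finite set of jumps of $u$ of size at least $\eta$. For $|X|$ small, each cell contains at most one point of $Z$, and $|u_x|(I)\le2\eta$ for every cell $I$ disjoint from $Z$.

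Consider the cell $(x_{i-1},x_i]$ containing a given $y\in Z$. Then $u(x_{i-1})\to u(y-)$ and $u(x_i)\to u(y)$. By the continuity of $\omega$, the restrictions of both $\chi[u^X]$ and $\chi[u]$ to this cell converge to $\delta_y\otimes\omega(u(y-),u(y))$.

Now let $I=(x_{i-1},x_i]$ be disjoint from $Z$. By \eqref{eq:R1}, all $k$-waves of $u$ and of $u^X$ in $I$ have speed $\lambda_k(u(x_i))+\const\eta$. Again by \eqref{eq:R1}, both $\mu_k(I)$ and $s_k(u(x_{i-1}),u(x_i))$ equal
\[
\ell_k(u(x_i))\cdot u_x(I)+\const\,|u_x|(I)^2 .
\]
So, for either sign, the amounts of $k$-waves of that sign which $u$ and $u^X$ have in $I$ differ by at most
\[
\tfrac12\big(|\mu_k|(I)-|\mu_k(I)|\big)+\const\,\eta\,|u_x|(I).
\]
The sum of $|\mu_k|(I)-|\mu_k(I)|$ over all cells tends to zero with $|X|$. This holds for any finite signed measure, as one sees by approximating $\sgn\mu_k$ in $L^1(|\mu_k|)$ by continuous functions. Therefore
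\[
\limsup_{|X|\to0}\big|\pair{\chi[u^X]-\chi[u]}{\psi}\big|\le\const\,\eta\,(\|\psi\|_\infty+\Lip\psi),
\]
and $\eta$ is arbitrary. The choice $\psi=1$ gives $V(u^X)\to V(u)$. Finally, $W(u^X)\to W(u)$ by Theorem~\ref{thm:BaMo}(d) and (f).
\end{proof}

\begin{lemma}\label{l:cut}
Let $u\in\mcD_c$, let $X$ be a grid for $u$, and let $\psi$ be of type $(A,B)$. Then
\[
\big|\pair{\chi[u]-\chi[u^X]}{\psi}\big|\le\mcE(u)-\mcE(u^X)+\const\,|X|\Lip\psi .
\]
\end{lemma}

\begin{proof}
Let $Y\supset X$ be a grid with the same endpoints. For each jump of $u^Y$ located at $y\in(x_{i-1},x_i]$, replace $\psi(y,\cdot)$ by $\psi(x_i,\cdot)$. This changes $\pair{\chi[u^Y]}{\psi}$ by $\const|X|\Lip\psi$. Next delete the values $u(y)$, $y\in Y\setminus X$, one at a time. Each deletion merges two jumps belonging to the same cell of $X$, so Lemma~\ref{l:inter} applies with $g=\psi(x_i,\cdot)$. Summing, we obtain the assertion with $u^Y$ in place of $u$. Now let $|Y|\to0$ and use Lemma~\ref{l:sample}.
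\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:defect}]
Pass to a subsequence that realizes the upper limit and converges almost everywhere. Let $X$ be a common grid made of points of convergence. The values of $u_m^X$ converge to those of $u^X$. Hence $\mcE(u_m^X)\to\mcE(u^X)$ and $\chi[u_m^X]\rightharpoonup\chi[u^X]$. Lemma~\ref{l:cut}, applied to $u_m$, gives
\[
\limsup_m\big|\pair{\chi[u_m]-\chi[u^X]}{\psi}\big|\le AG_*+BW_*-\mcE(u^X)+\const\,|X|\Lip\psi .
\]
Let $|X|\to0$ and use Lemma~\ref{l:sample}. The inequalities for $G$ and $W$ are the case $\psi=0$ with $(A,B)=(1,0)$ and $(0,1)$.
\end{proof}

\section{The kinetic equation}\label{s:kinetic}

Let $u$ be a solution and put $\chi(t):=\chi[u(t)]$. The precise form of Theorem~B(i) is as follows. Test functions are not required to vanish at $\sigma=0,1$.

\begin{theorem}[Kinetic equation]\label{thm:kinetic}
For every $\psi\in C_c(\R\times\Xi)$, the map $t\mapsto\pair{\chi(t)}{\psi}$ is right continuous. There are signed measures $\mfc,\mfa$ on $\Pi\times\Xi$, with total variations at most $\const\TV(\bar u)$ and $\const\TV(\bar u)^2$ respectively, such that
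\begin{equation}\label{eq:kinetic}
-\int_0^\infty\pair{\chi(t)}{\varphi_t+\sigma\varphi_x}\,dt=\int\varphi\,d\mfc-\int\varphi_\sigma\,d\mfa
\end{equation}
for all $\varphi\in C_c^\infty(\Pi\times\Xi)$.
\end{theorem}

The theorem follows from an estimate on short time intervals. This is where the locality in time of $\Upsilon$ is decisive.

\begin{prop}\label{prop:step}
Let $\bar u\in\mcD_c$. Then $G(u(t))$ and $W(u(t))$ are non-increasing. Let $\psi\in C_c^\infty(\R\times\Xi)$ be of type $(A,B)$, let $t\ge0$ and $h,\eta\in(0,1]$, and put $\Delta:=(G+W)(u(t))-(G+W)(u(t+h))$. Then
\begin{equation}\label{eq:step}
\begin{aligned}
&\big|\pair{\chi(t+h)-\chi(t)}{\psi}-h\pair{\chi(t)}{\sigma\psi_x}\big|\\
&\qquad\le\mcE(u(t))-\mcE(u(t+h))+\const\|\psi\|_{C^2}\,h\Big(\eta+\frac{h+\Delta}{\eta}\Big).
\end{aligned}
\end{equation}
\end{prop}

\subsection{The estimate on short intervals}

\begin{proof}[Proof of Prop.~\ref{prop:step}]
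Run the scheme of Section~\ref{ss:glimm} from the exact profile $v=u(t)$, with $\e=h/N$. Put $\chi_j:=\chi[v_j]$ and $\Delta_N:=(G+W)(v_0)-(G+W)(v_N)$.

\smallskip
\textit{Step 1 (one time step).} Let $\tilde\chi_j$ be obtained from $\chi_j$ by moving every wave of speed $\sigma>\theta_{j+1}$ to the right by $\e$. We claim that, for all $A,B$ and every $\phi$ of type $(A,B)$,
\begin{equation}\label{eq:onestep}
\big|\pair{\chi_{j+1}-\tilde\chi_j}{\phi}\big|\le\mcE(v_j)-\mcE(v_{j+1}).
\end{equation}
Write $v_{j,i}:=v_j(i\e)$. Let $w$ be the sampling of $S_\e v_j$ at the points $i\e$ and $(i+\theta_{j+1})\e$. Its list of values is
\[
\dots,\ v_{j+1,i-1},\ v_{j,i-1},\ v_{j+1,i},\ v_{j,i},\ \dots
\]
By Theorem~\ref{thm:BaMo}(c) and (d), $W(w)\le W(v_j)$. By the splitting property, $V(w)=V(v_j)$ and
\[
\tilde\chi_j=\sum_i\delta_{i\e}\otimes\big(\omega(v_{j+1,i-1},v_{j,i-1})+\omega(v_{j,i-1},v_{j+1,i})\big).
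\]
Deleting the values $v_{j,i-1}$ from the list of $w$ leaves the list of $v_{j+1}$. Apply Lemma~\ref{l:inter} to each deletion, with $g=\phi(i\e,\cdot)$, and sum. This proves \eqref{eq:onestep}. Taking $\phi=0$, we see that $G(v_j)$ and $W(v_j)$ are non-increasing in $j$.

\smallskip
\textit{Step 2 (freezing the waves).} The passage from $\chi_j$ to $\tilde\chi_j$ changes the integral of $\phi$ by $\const\,\e\Lip\phi$. Hence \eqref{eq:onestep} implies
\begin{equation}\label{eq:crude}
\big|\pair{\chi_j-\chi_0}{\phi}\big|\le\const(\|\phi\|_\infty+\Lip\phi)(h+\Delta_N),\qquad 0\le j\le N .
\end{equation}
Let $H=\mathbf 1_{(0,\infty)}$. By Taylor's formula,
\begin{equation}\label{eq:taylor}
\pair{\tilde\chi_j-\chi_j}{\psi}=\e\pair{\chi_j}{H(\sigma-\theta_{j+1})\psi_x}+\const\|\psi\|_{C^2}\e^2 .
\end{equation}
Set $H_\eta(y)=\min\{1,y^+/\eta\}$ and $K_\eta(y)=(2-|y|/\eta)^+$. These functions are $\eta^{-1}$-Lipschitz, and $|H-H_\eta|\le K_\eta$. Apply \eqref{eq:crude} to $H_\eta(\sigma-\theta)\psi_x$ and to $K_\eta(\sigma-\theta)$. For every $\theta$ we get
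\begin{equation}\label{eq:freeze}
\begin{aligned}
&\big|\pair{\chi_j}{H(\sigma-\theta)\psi_x}-\pair{\chi_0}{H_\eta(\sigma-\theta)\psi_x}\big|\\
&\qquad\le\const\|\psi\|_{C^2}\Big(\pair{\chi_0}{K_\eta(\sigma-\theta)}+\frac{h+\Delta_N}{\eta}\Big).
\end{aligned}
\end{equation}

\smallskip
\textit{Step 3 (averaging).} By equidistribution and equicontinuity, uniformly in $\sigma\in[0,1]$,
\begin{align*}
\frac1N\sum_{j=1}^NH_\eta(\sigma-\theta_j)&\to\int_0^1H_\eta(\sigma-\theta)\,d\theta\in[\sigma-\eta,\sigma],\\
\frac1N\sum_{j=1}^NK_\eta(\sigma-\theta_j)&\to\int_0^1K_\eta(\sigma-\theta)\,d\theta\le4\eta .
\end{align*}
Sum \eqref{eq:onestep} and \eqref{eq:taylor} over $j$, and use \eqref{eq:freeze} with $\theta=\theta_{j+1}$. For $N$ large we obtain
\begin{equation}\label{eq:discrete}
\begin{aligned}
&\big|\pair{\chi_N-\chi_0}{\psi}-h\pair{\chi_0}{\sigma\psi_x}\big|\\
&\qquad\le\mcE(v_0)-\mcE(v_N)+\const\|\psi\|_{C^2}\,h\Big(\eta+\frac{h+\Delta_N}{\eta}\Big).
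\end{aligned}
\end{equation}

\smallskip
\textit{Step 4 (the limit).} Let $N\to\infty$. Since $v_0$ is a sampling of $u(t)$, Lemma~\ref{l:sample} shows that $\chi_0$, $G(v_0)$, $W(v_0)$ converge to $\chi(t)$, $G(u(t))$, $W(u(t))$. Along a subsequence, $G(v_N)\to G_*$ and $W(v_N)\to W_*$. By Step~1 and Theorems~\ref{thm:glimm} and~\ref{thm:defect},
\[
G(u(t+h))\le G_*\le G(u(t)),\qquad W(u(t+h))\le W_*\le W(u(t)).
\]
This proves the monotonicity and gives $\lim\Delta_N\le\Delta$. Theorem~\ref{thm:defect} also gives
\[
\limsup_N\big|\pair{\chi_N-\chi(t+h)}{\psi}\big|\le AG_*+BW_*-\mcE(u(t+h)).
\]
Add this to the limit of \eqref{eq:discrete}. The unknown quantity $AG_*+BW_*$ cancels, and \eqref{eq:step} follows.
\end{proof}

\subsection{From short intervals to the equation}

\begin{proof}[Proof of Theorem~\ref{thm:kinetic}]
Suppose first that $\bar u\in\mcD_c$. The functions $G(u(t))$ and $W(u(t))$ are non-increasing and lower semicontinuous, hence right continuous. Take $\eta=1$ in \eqref{eq:step}. It follows that $t\mapsto\pair{\chi(t)}{\phi(t)}$ is right continuous and of bounded variation for every smooth, compactly supported $\phi(t,x,\xi)$.

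Let $\varphi\in C_c^\infty(\Pi\times\Xi)$, $A=\|\varphi\|_\infty$ and $B=\|\varphi_\sigma\|_\infty$. Apply \eqref{eq:step} with $t=ih$ and $\psi=\varphi((i+1)h)$, and sum by parts over $i$. With a constant $C_\varphi$ independent of $h$ and $\eta$,
\[
\Big|h\sum_i\pair{\chi(ih)}{(\varphi_t+\sigma\varphi_x)(ih)}\Big|\le\mcE(\bar u)+C_\varphi\Big(\eta+\frac h\eta\Big).
\]
The sum on the left is a Riemann sum of a function of bounded variation. Let $h\to0$ and then $\eta\to0$. By Theorem~\ref{thm:BaMo}(a),
\begin{equation}\label{eq:dual}
\Big|\int_0^\infty\pair{\chi(t)}{\varphi_t+\sigma\varphi_x}\,dt\Big|\le\const\Big(\TV(\bar u)\|\varphi\|_\infty+\TV(\bar u)^2\|\varphi_\sigma\|_\infty\Big).
\end{equation}

For general $\bar u$, extend $\bar u|_{[-R,R]}$ by its endpoint values. This increases neither $\TV$ nor $\|\cdot\|_{\BV}$. For $R$ large it does not change $u$ on a given bounded set, by \eqref{eq:local}. So right continuity and \eqref{eq:dual} hold for every solution.

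Finally, regard the left side of \eqref{eq:kinetic} as a linear functional of the pair $(\varphi,\varphi_\sigma)\in C_0(\Pi\times\Xi)^2$. By \eqref{eq:dual}, the Hahn--Banach and Riesz theorems provide $\mfc$ and $\mfa$.
\end{proof}

Let $\mfm$ be the projection of $|\mfc|+|\mfa|$ onto $\Pi$. It is a measure of mass $\const\TV(\bar u)$. Put $|\varphi|_*(t,x):=\sup_\xi\max\{|\varphi|,|\varphi_\sigma|\}$. From \eqref{eq:kinetic} and right continuity we get, for \emph{all} $0<t_1<t_2$,
\begin{equation}\label{eq:K}
\begin{aligned}
\Big|\pair{\chi(t_2)}{\varphi(t_2)}-\pair{\chi(t_1)}{\varphi(t_1)}-\int_{t_1}^{t_2}\pair{\chi(t)}{\varphi_t+\sigma\varphi_x}\,dt\Big|\qquad\\
\le\int_{(t_1,t_2]\times\R}|\varphi|_*\,d\mfm .
\end{aligned}
\end{equation}
By a cutoff in $x$, this holds for every smooth $\varphi$ that is bounded, together with its first derivatives, on $[t_1,t_2]\times\R\times\Xi$.

\section{Tangents at every point}\label{s:tangent}

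Here we prove Theorem~B(ii) and (iii). The point $P=(t_0,x_0)\in\Pi$ is arbitrary, and we write $p=(t-t_0,x-x_0)$, so that $p\cdot Du=(t-t_0)u_t+(x-x_0)u_x$.

\begin{theorem}[Radial estimate]\label{thm:radial}
The measure $|p|^{-2}|p\cdot Du|$ on $\Pi\setminus\{P\}$ has mass at most $\const\TV(\bar u)$.
\end{theorem}

\begin{theorem}[Tangents]\label{thm:tangent}
As $\rho\downarrow0$, the maps $u^\rho(p):=u(P+\rho p)$ converge in $\Lloc(\R^2)$ to a weak solution $U_P$ that is positively homogeneous of degree zero. For positive times, $U_P$ solves the Riemann problem $(u^-,u^+)$. For all but countably many unit vectors $p_0$, we have $u(P+\rho p)\to U_P(p_0)$ as $\rho\downarrow0$ and $p\to p_0$.
\end{theorem}

\subsection{The radial estimate}

\begin{proof}[Proof of Theorem~\ref{thm:radial}]
Let $\alpha(t,x,\sigma)\in[0,\pi]$ be the unoriented angle between $p$ and $(1,\sigma)$. Where $0<\alpha<\pi$, direct differentiation gives
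\[
\alpha_t+\sigma\alpha_x=-\frac{|x-x_0-\sigma(t-t_0)|}{|p|^2},\qquad|\alpha_\sigma|=\frac1{1+\sigma^2}.
\]
Choose a smooth $\Psi$ with $\Psi(0)=0$, $0\le\Psi'\le1$, and $\Psi'$ compactly supported in $(0,\pi)$. Then $\varphi=\Psi(\alpha)$ is smooth for $p\ne0$, and $|\varphi|_*\le\pi$. Its first derivatives are bounded on $\{|t-t_0|\ge\e\}$. Apply \eqref{eq:K} on $[\e,t_0-\e]$ and on $[t_0+\e,1/\e]$. Then let $\e\downarrow0$ and $\Psi'\uparrow1$. This gives
\[
\int_0^\infty\!\!\int\frac{|x-x_0-\sigma(t-t_0)|}{|p|^2}\,d\chi(t)\,dt\le2\pi\sup_tV(u(t))+\pi\,\mfm(\Pi)\le\const\TV(\bar u).
\]
By \eqref{eq:cl}, $p\cdot Du=dt\otimes\big((x-x_0)u_x(t)-(t-t_0)f(u(t))_x\big)$. It remains to apply \eqref{eq:d2} with $c(x)=(x-x_0)/(t-t_0)$, for each $t\ne t_0$.
\end{proof}

\subsection{Incoming and outgoing waves}
Put $\chi^\out:=\chi(t_0)$. By \eqref{eq:K}, the limit $\chi^\inn:=\lim_{t\uparrow t_0}\chi(t)$ exists in duality with $C_c(\R\times\Xi)$. Define measures on $\Xi$ by
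\[
\nu_P^\inn:=\chi^\inn(\{x_0\}\times\cdot),\qquad\nu_P^\out:=\chi^\out(\{x_0\}\times\cdot)=\omega(u^-,u^+).
\]
Let $I_r:=[x_0-r,x_0+r]$. From now on, $o(1)$ denotes a quantity $q(h,r)$ such that
\[
\lim_{r\to0}\limsup_{h\to0}|q(h,r)|=0 .
\]
We also fix $\zeta\in C_c^\infty(-1,1)$ with $0\le\zeta\le1$, $|\zeta'|\le3$, and $\zeta=1$ on $[-\frac12,\frac12]$.

\begin{lemma}\label{l:free}
Let either $h\downarrow0$ and $\nu=\nu_P^\out$, or $h\uparrow0$ and $\nu=\nu_P^\inn$. Then, for $g\in C(\Xi)$ and $\eta>0$:
\begin{enumerate}[(a)]
\item $\int_{I_r\times\Xi}g\,d\chi(t_0+h)=\pair{\nu}{g}+o(1)$;
\item $\chi(t_0+h)\big(\{(x,\xi):x\in I_r,\ |x-x_0-\sigma h|\ge\eta|h|\}\big)=o(1)$;
\item $u(t_0+h,x_0\pm r)=u^\pm+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi^\circ$ be $\chi^\out$ or $\chi^\inn$, according to the case. For $\psi\in C_c^\infty(\R\times\Xi)$, the function $\varphi=\psi(x-x_0-\sigma(t-t_0),\xi)$ solves $\varphi_t+\sigma\varphi_x=0$. Thus \eqref{eq:K} gives
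\begin{equation}\label{eq:T}
\big|\pair{\chi(t_0+h)}{\varphi(t_0+h)}-\pair{\chi^\circ}{\varphi(t_0)}\big|\le\int_{\{0<|t-t_0|\le|h|\}}|\varphi|_*\,d\mfm .
\end{equation}
The $\mfm$-measure of the domain of integration tends to zero with $h$.

For (a) we may take $g$ smooth and nonnegative. Use $\psi=g(\xi)\zeta(x/\varrho)$, with $\varrho=r/2$ and with $\varrho=4r$. If $|h|\le r/2$, the two functions $\varphi(t_0+h)$ bound $g\mathbf 1_{I_r}$ from below and from above, and $|\varphi|_*$ in \eqref{eq:T} is bounded in terms of $g$ alone. In both cases $\pair{\chi^\circ}{\varphi(t_0)}\to\pair{\nu}{g}$ as $r\to0$.

For (b) use $\psi=\zeta(x/(\eta|h|))$. Then $|\varphi|_*\le\max\{1,3/\eta\}$ in \eqref{eq:T}, and $\pair{\chi^\circ}{\varphi(t_0)}\ge\nu(\Xi)$. So the waves with $|x-x_0-\sigma h|<\eta|h|$ have mass at least $\nu(\Xi)-o(1)$. By (a), all the waves in $I_r$ have mass $\nu(\Xi)+o(1)$.

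For (c), by (b) and \eqref{eq:d1} the oscillation of $u(t_0+h)$ on $[x_0+r/2,x_0+r]$ is $o(1)$. As $h\to0$, its average there tends to that of $u(t_0)$, which tends to $u^+$ as $r\to0$. The argument for $u^-$ is the same.
\end{proof}

We will often use (a) in the form $\chi(t_0+h)(I_r\times F)\le\nu(F)+o(1)$ for closed $F\subset\Xi$.

\subsection{Convergence of the blow-up}

\begin{proof}[Proof of Theorem~\ref{thm:tangent}]
Let $B_R=\{|p|<R\}$, and let $0<\rho<\rho'$ be small. Differentiating $u^s$ in $s$ in the sense of distributions, and then using Fubini's theorem, we find
\[
\|u^{\rho'}-u^\rho\|_{L^1(B_R)}\le\int_\rho^{\rho'}\frac{|p\cdot Du|(B_{sR})}{s^3}\,ds\le\frac{R^2}2\int_{\{0<|p|<\rho'R\}}\frac{|p\cdot Du|}{|p|^2}.
\]
By Theorem~\ref{thm:radial}, the right side tends to zero with $\rho'$. So $u^\rho$ converges, and the limit is a weak solution invariant under dilations. Since $u^\rho(0,\cdot)$ converges to the Riemann datum $(u^-,u^+)$, \eqref{eq:local} identifies $U_P$ for positive times.

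The maps $u^\rho$ are uniformly Lipschitz in time with values in $\Lloc$. Hence $v_h(y):=u(t_0+h,x_0+hy)$ converges in $\Lloc(\R)$ as $h\downarrow0$, and also as $h\uparrow0$. By \eqref{eq:d1} and Lemma~\ref{l:free}(a), (b), with the corresponding $\nu$,
\[
\limsup_h\TV\big(v_h;[y_0-\eta,y_0+\eta]\big)\le\nu(\{|\sigma-y_0|\le2\eta\}).
\]
For all but countably many $y_0$, the right side tends to zero with $\eta$. At such $y_0$ the limit of $v_h$ is continuous, and $v_h(y)$ tends to its value as $h\to0$ and $y\to y_0$. The two horizontal directions are added to the exceptional set.
\end{proof}

\section{Structure outside a countable set}\label{s:structure}

We turn to Theorem~A. For $P\in\Pi$ put
\[
M(P):=\nu_P^\out(\Xi),\qquad M_0(P):=\max_y\nu_P^\out(\{\sigma=y\}).
\]
Then $J=\{M>0\}$. Let $\Theta_1$ be the set of atoms of $\mfm$. Let $\Theta_2:=\{M_0<M\}$ be the set of points from which waves of more than one speed emerge. Finally, let $\mcC(P)$ be the compact set of all limits of $u(P_m)$ along sequences $P_m\to P$.

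\begin{theorem}[Pointwise structure]\label{thm:structure}
The set $\Theta_0:=\Theta_1\cup\Theta_2$ is countable, and $u$ is continuous at every $P\notin J\cup\Theta_0$. At every $P\in J\setminus\Theta_0$ the following hold.
\begin{enumerate}[(i)]
\item $\omega(u^-,u^+)=M(P)\,\delta_{(e,\sigma_0)}$ for some sign $e$, some $k$, and some $\sigma_0\in\Lambda_k$. The states $u^\pm$ form a Liu admissible discontinuity of speed $\sigma_0$, and the limits in Theorem~A(ii) hold.
\item Put $z(w):=e\,\ell_k(0)\cdot w$. Then $z$ is injective on $\mcC(P)$. Every $w\in\mcC(P)$ satisfies $z(u^-)\le z(w)\le z(u^+)$ and
\begin{equation}\label{eq:RH}
f(w)-f(u^-)=\sigma_0(w-u^-).
\end{equation}
\item Let $c\in(z(u^-),z(u^+))\setminus z(\mcC(P))$. There is a Lipschitz function $y_c$, defined near $t_0$, with graph contained in $J$, such that $y_c(t_0)=x_0$, $\dot y_c(t_0)=\sigma_0$, and near $P$
\[
z(u(t,x))>c\iff x\ge y_c(t).
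\]
\end{enumerate}
\end{theorem}

\begin{remark}\label{rmk:classical}
Suppose that $\mcC(P)=\{w_0,\dots,w_l\}$, ordered by $z$. Choosing one level $c$ between each pair of consecutive states, we get curves $y_1\le\dots\le y_l$ that are tangent at $P$. By (iii), $u$ tends to $w_0=u^-$ on the left of $y_1$, to $w_l=u^+$ on the right of $y_l$, and to $w_i$ between $y_i$ and $y_{i+1}$. This is the picture of \cite[Theorem~1.1]{BY1}. The jump is \emph{simple} if no small state with $z(u^-)<z(w)<z(u^+)$ satisfies \eqref{eq:RH}, as happens for every shock of a GNL field. In that case $l=1$, which is the picture of \cite{BL}.
\end{remark}

\subsection{The exceptional set}

\begin{lemma}\label{l:count}
The set $\Theta_2$ is countable.
\end{lemma}

\begin{proof}
Let $P_m=(t_0+h_m,x_m)\to P$, with $h_m\ge0$ and $P_m\ne P$. We claim that
\[
\limsup_mM(P_m)\le M_0(P).
\]
Along the indices with $h_m=0$ we have $M(P_m)\to0$, because $\chi(t_0)$ is a finite measure. Along the others we may assume that $y_m:=(x_m-x_0)/h_m\to y\in[-\infty,\infty]$. By Lemma~\ref{l:free}(b), the waves at $P_m$ with $|\sigma-y_m|\ge\eta$ have vanishing mass. By Lemma~\ref{l:free}(a), the mass of the remaining ones has upper limit at most $\nu_P^\out(\{|\sigma-y|\le2\eta\})$. Letting $\eta\to0$ proves the claim.

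Hence for each $P\in\Theta_2$ there are rationals $q,\rho>0$ such that $M(P)>q$, while $M(P')<q$ whenever $P'=(t',x')$, $0<|P'-P|<\rho$ and $t'\ge t_0$. Two distinct points with the same pair $(q,\rho)$ are at distance at least $\rho$, as one sees by applying this property to the earlier one. So each pair accounts for countably many points.
\end{proof}

\subsection{The remaining points}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
The set $\Theta_1$ is countable because $\mfm$ is finite, so $\Theta_0$ is countable. Let $P\notin\Theta_0$. In \eqref{eq:K} take $\varphi=g(\xi)\zeta((x-x_0)/r)$, $t_2=t_0$ and $t_1\uparrow t_0$. This gives
\[
|\pair{\chi^\out-\chi^\inn}{\varphi}|\le\|g\|_{C^1}\,\mfm(\{t_0\}\times I_r).
\]
As $r\to0$ we obtain $\nu_P^\inn=\nu_P^\out$. So Lemma~\ref{l:free} holds with one measure $\nu$ for both signs of $h$. In what follows the case $h=0$ is immediate, since $\chi(t_0)((I_r\setminus\{x_0\})\times\Xi)\to0$.

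If $P\notin J$, then $\nu=0$. By \eqref{eq:d1} and Lemma~\ref{l:free}(a), the variation of $u(t_0+h)$ on $I_r$ is $o(1)$. Together with Lemma~\ref{l:free}(c), this proves continuity at $P$. From now on let $P\in J$.

\smallskip
\textit{Item (i).} Since $P\notin\Theta_2$, all waves of $(u^-,u^+)$ have the same speed $\sigma_0$. They therefore belong to one family and have one sign. By \eqref{eq:R2}, the solution of this Riemann problem is a single jump of speed $\sigma_0$. It is a trajectory of $S$, so it satisfies the Rankine--Hugoniot and Liu conditions.

A wave with $|x-x_0-\sigma_0h|\ge\eta|h|$ has either $|\sigma-\sigma_0|\ge\eta/2$ or $|x-x_0-\sigma h|\ge\eta|h|/2$. So Lemma~\ref{l:free}(a), (b) give
\begin{equation}\label{eq:sector}
\chi(t_0+h)\big(\{x\in I_r:|x-x_0-\sigma_0h|\ge\eta|h|\}\times\Xi\big)=o(1).
\end{equation}
The one-sided limits follow from \eqref{eq:sector}, \eqref{eq:d1} and Lemma~\ref{l:free}(c).

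\smallskip
\textit{Item (ii).} By \eqref{eq:d2}, \eqref{eq:d3} and Lemma~\ref{l:free}(a), at time $t_0+h$ we have
\begin{equation}\label{eq:mono}
\TV\big(f(u)-\sigma_0u;I_r\big)=o(1),\qquad\big(z(u)_x\big)^-(I_r)=o(1).
\end{equation}
Compare $u(t_0+h,x)$ with $u(t_0+h,x_0\pm r)$ and use Lemma~\ref{l:free}(c). This yields \eqref{eq:RH} and the two inequalities.

If $w\ne w'$ both satisfy \eqref{eq:RH}, then $w-w'$ is an eigenvector of $\int_0^1Df(w'+s(w-w'))\,ds$ with eigenvalue $\sigma_0\in\Lambda_k$. This matrix is close to $Df(0)$. So $w-w'$ is almost parallel to $r_k(0)$, and $z(w)\ne z(w')$.

\smallskip
\textit{Item (iii).} Since $c\notin z(\mcC(P))$, there is $d>0$ such that $|z(u)-c|>d$ near $P$. By \eqref{eq:mono} and Lemma~\ref{l:free}(c), we can choose $r$, and then $h_0$, so that for $|t-t_0|\le h_0$:
\begin{itemize}
\item $|z(u(t))-c|>d$ on $I_r$;
\item $z(u(t,x_0-r))<c<z(u(t,x_0+r))$;
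\item the negative variation of $z(u(t))$ on $I_r$ is less than $2d$.
\end{itemize}
Then $z(u(t,\cdot))$ passes the level $c$ exactly once in $I_r$, by an upward jump. Call its position $y_c(t)$. Between $y_c(t)$ and $y_c(t')$, the functions $z(u(t))$ and $z(u(t'))$ differ by more than $2d$. Hence
\[
2d\,|y_c(t)-y_c(t')|\le\const\|u(t)-u(t')\|_{L^1}\le\const|t-t'| .
\]
Clearly $y_c(t_0)=x_0$. The strength of the jump at $y_c(t)$ is bounded below, so \eqref{eq:sector} forces $\dot y_c(t_0)=\sigma_0$.
\end{proof}

\section{Shock curves}\label{s:curves}

The next statement is Theorem~A(iii). It covers all jumps, including those for which no level $c$ as in Theorem~\ref{thm:structure}(iii) exists.

\begin{theorem}[Curves with BV speed]\label{thm:curves}
There are countably many Lipschitz functions $\gamma_j\colon\R\to\R$, with $\dot\gamma_j\in\BV(\R)$, whose graphs cover $J$. For all but countably many $P\in J$, every $\gamma_j$ through $P$ is differentiable at $t_0$, with derivative $\sigma_0$.
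\end{theorem}

\begin{proof}
\textit{Step 1 (localization).} Consider the countably many triples $(q,T,I)$, formed by a rational $q>0$ and bounded open intervals $T\subset(0,\infty)$, $I\subset\R$ with rational endpoints, such that
\begin{equation}\label{eq:box}
\sup_{t\in T}\chi(t)(I\times\Xi)\le\tfrac54q,\qquad\mfm(T\times I)<\tfrac18q .
\end{equation}
To each triple associate the set
\[
F:=\big\{(t,x)\in(T\times I)\setminus\Theta_0:\ M(t,x)\ge q,\ \dist(x,\R\setminus I)>2|T|\big\}.
\]
These sets cover $J\setminus\Theta_0$. Indeed, given $P$, choose $q\in(\frac45M(P),M(P))$, then $I$ small, and then $T$ small. The first condition in \eqref{eq:box} holds by Lemma~\ref{l:free}(a), and the second holds because $P\notin\Theta_1$. By \eqref{eq:box}, each $F$ has at most one point at any given time.

\smallskip
\textit{Step 2 (two points).} Let $(t_1,x_1),(t_2,x_2)\in F$ have speeds $\sigma_1,\sigma_2$, with $h:=t_2-t_1>0$. We claim that
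\begin{equation}\label{eq:two}
\max\Big\{|\sigma_2-\sigma_1|,\ \Big|\frac{x_2-x_1}h-\sigma_2\Big|\Big\}\le\frac8q\,\mfm\big((t_1,t_2]\times I\big).
\end{equation}
Let $d$ be the minimum of $1$ and the left side. We may assume $d>0$. Put
\[
\varphi:=d\;\zeta\Big(\frac{\sigma-\sigma_1}d\Big)\,\zeta\Big(\frac{x-x_1-\sigma(t-t_1)}{dh}\Big).
\]
Then $\varphi_t+\sigma\varphi_x=0$. For $t\in[t_1,t_2]$ we have $|\varphi|_*\le6$, and $\varphi$ vanishes unless $|x-x_1|\le2h$, hence unless $x\in I$.

At time $t_1$, the jump at $x_1$ alone gives $\pair{\chi(t_1)}{\varphi(t_1)}\ge qd$. At time $t_2$, $\varphi$ vanishes on the waves of the jump at $x_2$, and the other waves in $I$ have mass at most $q/4$. So $\pair{\chi(t_2)}{\varphi(t_2)}\le qd/4$. By \eqref{eq:K},
\[
\tfrac34qd\le6\,\mfm\big((t_1,t_2]\times I\big).
\]
By \eqref{eq:box} this forces $d<1$, and \eqref{eq:two} follows.

\smallskip
\textit{Step 3 (interpolation).} Take points $(t_i,x_i)\in F$, with $t_1<\dots<t_N$ and speeds $\sigma_i$. Join them by a polygonal line and extend it affinely to $\R$. Let $a_i$ be its slope on $(t_{i-1},t_i)$, and put $b_i:=\frac8q\mfm((t_{i-1},t_i]\times I)$. Then $\sum b_i<1$. By \eqref{eq:two}, $|a_i|\le2$ and
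\[
|a_{i+1}-a_i|\le|a_{i+1}-\sigma_{i+1}|+|\sigma_{i+1}-\sigma_i|+|\sigma_i-a_i|\le2b_{i+1}+b_i .
\]
So the slope has total variation at most $3$. Let the finite set increase to a dense subset of $F$. By the Arzel\`a--Ascoli theorem, a subsequence of the polygonal lines converges to a Lipschitz function $\gamma$. Its graph contains $F$, and $\TV(\dot\gamma)\le3$. The points of $\Theta_0$, and the sets $F$ consisting of one point, are covered by straight lines.

\smallskip
\textit{Step 4 (tangency).} Each $\gamma_j$ is differentiable outside a countable set. For each integer $N$, the set $\{t>0:M(t,\gamma_j(t))\ge1/N\}$ has countably many isolated points. Discard the corresponding points of the graphs, together with $\Theta_0$. If $P\in J$ is a remaining point on $\gamma_j$, there are times $t_m\to t_0$, $t_m\ne t_0$, with $M(t_m,\gamma_j(t_m))$ bounded below. By \eqref{eq:sector}, $(\gamma_j(t_m)-x_0)/(t_m-t_0)\to\sigma_0$.
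\end{proof}

\section{Further properties}\label{s:further}

It remains to prove the assertion on LD fields in Theorem~A(iv), and Theorem~B(iv).

\subsection{Linearly degenerate fields}

\begin{theorem}\label{thm:LD}
Suppose that the $k$-th field is LD, the other fields being arbitrary. Then $\mcC(P)=\{u^-,u^+\}$ at all but countably many jumps $P\in J\setminus\Theta_0$ of the $k$-th family.
\end{theorem}

\begin{proof}
By \eqref{eq:local} we may assume $\bar u\in\mcD_c$. Let $Q(v):=\sum_x\mu_k(\{x\})^2$, where $\mu_k$ is the wave measure of $v$. We first show that $G-Q$ is non-increasing along $u$.

In an interaction, \eqref{eq:unmatched} gives
\[
s_k^2-(s_k')^2-(s_k'')^2=\big(s_k^2-(s_k'+s_k'')^2\big)+2s_k's_k''\ge-\const\,\delta_1\big(G(v)-G(\hat v)\big).
\]
So $G-Q$ does not increase in interactions, if $\delta_1$ is small. Next, $Q(v^X)\to Q(v)$ as $|X|\to0$. Indeed, in the proof of Lemma~\ref{l:sample} the contributions of the cells meeting $Z$ converge, and the other cells contribute $\const\eta$ to both quantities. Refining a grid as in Lemma~\ref{l:cut}, we get $(G-Q)(v^X)\le(G-Q)(v)$. Sampling at points of convergence, as in the proof of Theorem~\ref{thm:defect}, then shows that $G-Q$ is lower semicontinuous along sequences as in that theorem.

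Since the field is LD, all $k$-waves of a Riemann problem have the same speed. They are therefore never split, and $Q(w)=Q(v_j)$ in Step~1 of the proof of Prop.~\ref{prop:step}. Thus $G-Q$ does not increase along the Glimm scheme. By lower semicontinuity, it does not increase along $u$.

It follows that $t\mapsto Q(u(t))$ is a difference of monotone functions. Discard the countably many times at which it is discontinuous or $\mfm(\{t\}\times\R)>0$. This removes only countably many points of $J$. Let $P$ be a remaining jump of the $k$-th family.

As $t\to t_0$, we have $\chi(t)\rightharpoonup\chi(t_0)$, and hence $|\mu_k(t)|\otimes|\mu_k(t)|$ converges weakly. Its mass on the diagonal is $Q(u(t))$, which converges to $Q(u(t_0))$. Its mass on the closed set $\{(x,x):|x-x_0|\ge r\}$ is upper semicontinuous. Therefore
\[
\liminf_{t\to t_0}\sum_{|x-x_0|<r}\mu_k(t)(\{x\})^2\ge M(P)^2 .
\]
The total mass of the waves in $I_r$ is $M(P)+o(1)$, so a single jump carries mass at least $M(P)-o(1)$. Away from that jump, the variation of $u(t)$ in $I_r$ is $o(1)$. Lemma~\ref{l:free}(c) now gives $\mcC(P)=\{u^-,u^+\}$.
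\end{proof}

\subsection{Stability of shocks}
Let $u_m$ be solutions with $\bar u_m\to\bar u$ in $\Lloc$. For a linear flux the $u_m$ may be smooth, so not every jump of $u$ can persist. Call a level $c\in(z(u^-),z(u^+))$ \emph{noncontact} if no state $w$ with $|w|\le\delta_1$ and $z(w)=c$ satisfies \eqref{eq:RH}. For a simple jump, every level is noncontact.

\begin{theorem}[Stability]\label{thm:stab}
After passing to a subsequence, there is a countable set $\Theta_*\supset\Theta_0$ such that the following hold at every $P\in J\setminus\Theta_*$.
\begin{enumerate}[(i)]
\item If $P_m\to P$, then every limit point $w$ of $u_m(P_m)$ satisfies \eqref{eq:RH}.
\item Let $c$ be a noncontact level. There are $d,h_0>0$ such that, for $m$ large and $|t-t_0|\le h_0$, the function $z(u_m(t,\cdot))$ jumps upward across $(c-d,c+d)$ at a point $y_m(t)$. Moreover $y_m\to y_c$ uniformly.
\end{enumerate}
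\end{theorem}

\begin{proof}
Let $\chi_m,\mfm_m$ be associated with $u_m$. Their masses are uniformly bounded. By \eqref{eq:K}, for each $\psi\in C_c^\infty$ the functions $t\mapsto\pair{\chi_m(t)}{\psi}$ have uniformly bounded variation on bounded intervals. By Helly's theorem and a diagonal argument, we may assume that $\mfm_m\rightharpoonup\mfm_*$ and that $\chi_m(t)\rightharpoonup\chi_*(t)$ for every $t>0$, in duality with $C_c$. Put $\nu_P^*:=\chi_*(t_0)(\{x_0\}\times\cdot)$.

For $h>0$, inequality \eqref{eq:T} passes to the limit, with right side $\int_{[t_0,t_0+h]\times\R}|\varphi|_*\,d\mfm_*$. On this strip, the test functions in the proof of Lemma~\ref{l:free}(a), (b) have $|\varphi|_*$ bounded and supports that shrink to $P$. So, if $P$ is not an atom of $\mfm_*$, these two statements hold for $\chi_*$ and $\nu_P^*$ as $h\downarrow0$. The proof of Lemma~\ref{l:count} uses nothing else. Hence, outside a countable set $\Theta_*\supset\Theta_0$, the point $P$ is not an atom of $\mfm_*$, and $\nu_P^*$ is concentrated on a single speed $\sigma_*$.

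\smallskip
\textit{Item (i).} Let $P_m=(t_m,x_m)$. Apply \eqref{eq:K} to $u_m$ between the times $t_0$ and $t_m$, with
\[
\varphi=(\sigma-\sigma_*)^2\,\zeta\Big(\frac{x-x_0-\sigma(t-t_0)}{4r}\Big).
\]
This gives
\[
\limsup_m\int_{I_r\times\Xi}(\sigma-\sigma_*)^2\,d\chi_m(t_m)\le\pair{\chi_*(t_0)}{\varphi(t_0)}+\const\,\mfm_*\big([t_0-r,t_0+r]\times I_{5r}\big),
\]
and the right side tends to zero with $r$. By \eqref{eq:d2} and the Cauchy--Schwarz inequality,
\[
\lim_{r\to0}\limsup_m\TV\big(f(u_m(t_m))-\sigma_*u_m(t_m);I_r\big)=0 .
\]
Since $u_m(t_m)\to u(t_0)$ in $\Lloc$, we conclude that
\[
f(w)-\sigma_*w=f(u^-)-\sigma_*u^-=f(u^+)-\sigma_*u^+ .
\]
The second equality forces $\sigma_*=\sigma_0$, and the first is then \eqref{eq:RH}.

\smallskip
\textit{Item (ii).} By (i) and compactness, there are $d>0$ and a neighborhood of $P$ on which $|z(u_m)-c|>d$ for all large $m$. By \eqref{eq:local}, $u_m(t)\to u(t)$ in $\Lloc$, uniformly for $t$ near $t_0$. Fix a small $\e>0$. By Theorem~\ref{thm:structure}(iii), for $m$ large, uniformly in such $t$, the function $z(u_m(t))$ is below $c$ somewhere in $(y_c(t)-\e,y_c(t))$ and above $c$ somewhere in $(y_c(t),y_c(t)+\e)$. Between these two points it must jump upward across $(c-d,c+d)$. Letting $\e\to0$ slowly as $m\to\infty$ gives $y_m$.
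\end{proof}

\end{document}
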